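\documentclass[oneside]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\J}{\mathcal{J}}

\begin{document}

\title{On Graham's problem and restricted digits in several bases: a power saving}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g_1,\dots,g_r$ be pairwise multiplicatively independent bases, with digit sets $D_1,\dots,D_r$ satisfying $\sum_i\log|D_i|/\log g_i>r-1$. We show that there are $c>0$ and infinitely many integers $x$ which have no digit outside $D_1$ in base $g_1$, and at most $(\log x)^{1-c}$ digits outside $D_i$ in every other base $g_i$. In particular, the part of $\binom{2x}{x}$ composed of the primes $3,5,7$ is infinitely often at most $\exp((\log x)^{1-c})$. The main tool is an entropy inequality that compares an arbitrary large fibre of a product of Cantor sets with a typical fibre, below the natural scale.
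\end{abstract}

\maketitle

\section{Introduction}

Let $r\ge2$, and let $g_1,\dots,g_r\ge2$ be pairwise multiplicatively independent integers. For each $i$ fix a non-empty set of digits $D_i\subset\{0,\dots,g_i-1\}$, and put
\[
s=\sum_{i=1}^r\frac{\log|D_i|}{\log g_i}.
\]
If expansions in different bases behaved independently, about $N^{s-(r-1)}$ integers up to $N$ would have all their base $g_i$ digits in $D_i$ for every $i$. The natural condition for the existence of many such integers is therefore
\begin{equation}\label{E1}
s>r-1 .
\end{equation}
Assuming only (\ref{E1}), we construct integers which violate the digit restrictions at very few places.

\subsection{Background for the problem}

By Kummer's theorem, an odd prime $p$ fails to divide $\binom{2x}{x}$ exactly when every base $p$ digit of $x$ is less than $p/2$. Erd\H{o}s, Graham, Ruzsa and Straus \cite{EGRS} proved that any two odd primes are avoided by infinitely many central binomial coefficients. Graham asked whether $\binom{2x}{x}$ is coprime to $105=3\cdot5\cdot7$ infinitely often. Here $s=2.025\ldots$, so (\ref{E1}) holds by a small margin. The heuristic above was given in this case by Pomerance \cite{P}. Bloom and Croot \cite[Conjecture 1]{BC} extended it to a conjecture about small digits in any number of coprime bases.

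For upper bounds, the expected exponent is known. Furstenberg's intersection conjecture was proved by Shmerkin \cite{S} and Wu \cite{W}, and was extended to any number of bases by Corso and Shmerkin \cite{CS}.

\subsection{The main result}

\begin{thm*}
Assume (\ref{E1}). Then there are $c>0$ and infinitely many positive integers $x$ such that

(i) every base $g_1$ digit of $x$ lies in $D_1$, and

(ii) for $2\le i\le r$, at most $(\log x)^{1-c}$ base $g_i$ digits of $x$ lie outside $D_i$.
\end{thm*}

This gives the weak form of the conjecture of Bloom and Croot, in which a vanishing proportion of the digits may be exceptional, in the whole conjectured range and with a power saving. It falls short of answering Graham's question, which allows no exceptional digit.

\subsection{Explicit examples}

For any three distinct odd primes, infinitely many $\binom{2x}{x}$ are coprime to the first and are divisible by the other two to powers at most $(\log x)^{1-c}$ (Corollary \ref{C2}). This includes $3,5,7$ in any order. For typical $x$ these powers have order $\log x$.

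For two bases one may take $g_1=3$, $g_2=4$ and $D_1=D_2=\{0,1\}$. Thus infinitely many sums $x$ of distinct powers of $3$ have at most $(\log x)^{1-c}$ digits equal to $2$ or $3$ in base $4$.

\subsection{Comparison with recent work}

Croot, Mousavi and Schmidt \cite{CMS} showed that if $r$ primes are large in terms of $r$ and $\epsilon$, then infinitely often each such prime $p$ divides $\binom{2x}{x}$ to a power at most $\epsilon\log x/\log p$. The closest earlier result is that of Bloom and Croot \cite{BC}. For coprime bases that are large in terms of $r$, and for any $\epsilon>0$, they find infinitely many $x$ with all but $\epsilon\log x$ digits small in every base. Their condition is stronger than (\ref{E1}) and does not cover $3,5,7$. Yu \cite{Y} connected these questions with projections of fractals, and found infinitely many integers with no zero digit in several large bases.

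The theorem above reaches the threshold (\ref{E1}), allows arbitrary digit sets, and replaces $\epsilon\log x$ by $(\log x)^{1-c}$. It does not need the numbers $1/\log g_i$ to be linearly independent over $\mathbb{Q}$.

\subsection{About the proof}

We choose the digits in all bases together, starting from the most significant. The differences between the $r$ partial expansions form a vector in $\R^{r-1}$. We keep this vector at points where a projection of the product of the $r$ Cantor measures has density bounded below. For this we need the density to be nearly the same at two different resolutions, at \emph{every} point.

Fourier analysis gives such a statement in mean square, except near certain resonant scales. A counting argument in the style of Erd\H{o}s and Kahane (see \cite{PSS}) shows that resonant scales are rare, and we spend the exceptional digits on them. In the mean square estimate we set aside a fraction of the digits to provide decay, an idea due to Shmerkin \cite{S0}. Related weighted estimates appear in \cite{CFMZ}.

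The new ingredient is Proposition \ref{P3}, which takes us from mean square to every point. It says that a fibre of nearly maximal entropy is as well spread as a typical fibre, at all finer resolutions. Such a fibre cannot be concentrated on the small set left uncontrolled by the mean square estimate. The proof uses the telescoping identity from the comparison of noisy channels by K\"orner and Marton \cite{KM}, the slicing theorem of \cite{CS}, and two pigeonhole arguments over scales.

\subsection{Outline of the paper}

Section \ref{S2} contains the precise statements. Section \ref{S3} derives the theorem from Proposition \ref{P3} and Lemmas \ref{L4}--\ref{L6}. Section \ref{S4} collects what we need about slices, including Lemma \ref{L4}. Proposition \ref{P3} is proved in Section \ref{S5}, and Lemmas \ref{L5} and \ref{L6} in Section \ref{S6}.

\section{Statement of the main result}\label{S2}

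Let $g_i$, $D_i$ and $s$ be as above. For a positive integer $x$, let $\mathcal{E}_i(x)$ be the number of base $g_i$ digits of $x$ that are not in $D_i$. Leading zeros are not counted.

\begin{thm}\label{T1}
If $s>r-1$, then there are $c>0$ and infinitely many $x\ge1$ with
\[
\mathcal{E}_1(x)=0\quad\text{and}\quad \mathcal{E}_i(x)\le(\log x)^{1-c}\ \text{ for }2\le i\le r .
\]
\end{thm}

\begin{cor}\label{C2}
Let $p_1,\dots,p_r$ be distinct odd primes with
\[
\sum_{i=1}^r\frac{\log(2p_i/(p_i+1))}{\log p_i}<1 .
\]
Then there are $c>0$ and infinitely many $x$ such that $p_1\nmid\binom{2x}{x}$ and the exponent of every $p_i$ in $\binom{2x}{x}$ is at most $(\log x)^{1-c}$. The hypothesis holds for any three distinct odd primes.
\end{cor}

\begin{proof}
Take $g_i=p_i^M$. Let $D_i$ consist of the numbers below $g_i$ whose base $p_i$ digits are less than $p_i/2$, with $(g_i-1)/2$ removed. For large $M$ we have $s>r-1$.

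The exponent of $p_i$ in $\binom{2x}{x}$ is the number of carries in the addition $x+x$ in base $p_i$. A block from $D_i$ never passes a carry to the next block, and it contains no carry unless it receives one. So the exponent is at most $2M\mathcal{E}_i(x)$, and Theorem \ref{T1} applies after decreasing $c$.

The terms of the sum for $p=3,5,7$ are less than $0.370$, $0.318$ and $0.288$. For $p\ge11$ the term is less than $\log2/\log11<0.290$. This gives the last assertion.
\end{proof}

\section{Proof of the main result}\label{S3}

From now on we assume (\ref{E1}), which forces $|D_i|\ge2$ for all $i$. Write
\[
d=r-1,\qquad\sigma=s-d>0,\qquad g=\max_i g_i .
\]
Implied constants may depend on the bases and the digit sets. Logarithms are natural.

\subsection{Words, entropy and frequencies}

A \emph{place} is a pair $(i,k)$ with $1\le i\le r$ and $k\ge0$ an integer. It lies in an interval $J\subset[0,\infty)$ if $k\log g_i\in J$. A \emph{word} on $J$ assigns a digit $u_{i,k}\in D_i$ to each place in $J$. There are $e^{s|J|+O(1)}$ words on $J$. Restrictions of words are indicated by subscripts, and $u'$ always denotes a uniformly random word.

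Define $\pi:\R^r\to\R^d$ by $\pi(x)=(x_2-x_1,\dots,x_r-x_1)$, and let $e_1,\dots,e_r$ be the standard basis of $\R^r$. For a word $u$, or any finite array of integers indexed by places, put
\[
S(u)=\sum_{(i,k)}u_{i,k}\,g_i^k\,\pi(e_i)\in\Z^d .
\]
Fix $C_0$ such that $|S(u)|\le C_0e^b$ for all $b$ and all words on $[0,b)$. Let $\mu_J$ be the law of $S(u'_J)$.

A set $Q$ of places is \emph{periodic} if each set $\{k:(i,k)\in Q\}$ is periodic. If these sets have densities $\delta_i$, we write $s_Q=\sum_i\delta_i\log|D_i|/\log g_i$.

We write $H$ for Shannon entropy and $I$ for mutual information. For a random vector $X\in\R^d$, let $H_\rho(X)$ be the entropy of the cube containing $X$ in the standard grid of side $\rho$.

Fix a positive difference $q_i$ of two elements of $D_i$. For $\xi\in\R^d$ put $\xi_i=\langle\xi,\pi(e_i)\rangle$ for $1\le i\le r$, so that $\sum_i\xi_i=0$. We say that $\xi$ \emph{marks} the place $(i,k)$ if
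\[
\operatorname{dist}(q_i\xi_ig_i^k,\Z)\ge1/(2g_i).
\]
The \emph{level} of $\xi\ne0$ is the integer $j$ with $e^{-j-1}<|\xi|\le e^{-j}$.

\subsection{Statement of auxiliary claims}

\begin{prop}\label{P3}
For all $\epsilon>0$ and $C\ge1$ there are $\eta>0$ and $L_0$ with the following property. Let $W=[a,a+L)$ with $a\ge0$ and $L\ge L_0$. Let $u$ be a random word on $W$ such that
\begin{equation}\label{E2}
H(u)\ge(\sigma-\eta)L,\quad\text{and $S(u)$ lies in a fixed ball of radius $Ce^a$.}
\end{equation}
Then for every $0<\rho\le e^a$,
\[
H_\rho(S(u))\ge H_\rho(S(u'_W))-(d+\epsilon)L .
\]
\end{prop}

The next lemma shows, among other things, that the entropy in (\ref{E2}) is nearly the largest possible.

\begin{lem}\label{L4}
Let $Q$ be periodic with $s_Q>d$, and let $\epsilon>0$. For all $J=[a,b)\subset[0,\infty)$ and $y\in\R^d$,
\[
\PP\big(|S(u'_{J\cap Q})-y|\le e^a\big)\ll_{Q,\epsilon}e^{-(d-\epsilon)|J|}.
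\]
\end{lem}

\begin{lem}\label{L5}
There are $\beta,c_0\in(0,1)$ such that the following holds. Call an integer $j\ge0$ \emph{$m$-resonant} if some $\xi$ of level $j$ marks fewer than $\beta m$ places in $[j,j+m)$. Then for integers $1\le m\le\log n$, the number of $m$-resonant $j\le n$ is $O(ne^{-c_0m})$.
\end{lem}

\begin{lem}\label{L6}
There is $c_1\in(0,1)$ such that the following holds for all $\epsilon>0$, $k\ge0$ and $J=[a,b)\subset[0,\infty)$. Let $\Xi$ be a Borel subset of a ball of radius $e^{-a}$, and suppose that every $\xi\in\Xi$ marks at least $k$ places in $J$. Then
\[
e^{db}\int_\Xi|\widehat{\mu_J}(\xi)|^2\,d\xi\ll_\epsilon e^{\epsilon|J|-c_1k}.
\]
\end{lem}

\subsection{Proof of Theorem \ref{T1}}

Let $n$ be a large integer, and put
\[
\ell=\lfloor\log n\rfloor,\qquad\theta=\frac{c_1\beta}{10r},\qquad\Delta=\lfloor\theta\ell\rfloor .
\]
Call an integer $b\ge5\ell$ \emph{regular} if no integer in $[b-5\ell,b]$ is $\Delta$-resonant or $\ell$-resonant.

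Fix a smooth compactly supported $\psi\ge0$ on $\R^d$ with integral $1$, and a constant $\kappa>0$, such that $\psi\ge2\kappa$ on the ball $B(0,3C_0)$. Put
\[
\psi_j(x)=e^{-dj}\psi(e^{-j}x),\qquad F_{b,j}=e^{db}\,\mu_{[0,b)}*\psi_j .
\]

\begin{lem}\label{L7}
As $n\to\infty$, we have $\|F_{b,b-2\ell}-F_{b,b-4\ell}\|_\infty\to0$ uniformly over regular $b$.
\end{lem}

\begin{proof}
Let $\chi_j=\psi_j-\psi_{j-1}$. It is enough to bound $e^{db}\mu_{[0,b)}*\chi_j$ by a quantity exponentially small in $\ell$, for each integer $j\in(b-4\ell,b-2\ell]$. Put
\[
a=j+2\Delta,\quad W=[a,b),\quad L=b-a,\quad\rho=e^{j-\Delta},\quad f=e^{da}\mu_{[0,a)}*\chi_j .
\]
Then $\ell\le L\le4\ell$, the function $f$ is supported in a ball of radius $O(e^a)$, and
\begin{equation}\label{E3}
e^{db}\mu_{[0,b)}*\chi_j(y)=e^{dL}\,\EE f(y-S(u'_W)).
\end{equation}
By Lemma \ref{L4}, for every $\epsilon'>0$,
\begin{equation}\label{E4}
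\|f\|_\infty+e^j\|\nabla f\|_\infty\ll_{\epsilon'}e^{\epsilon'\Delta}.
\end{equation}
Set $\gamma=c_1\beta/2$ and $\epsilon=\gamma\theta/100$.

\emph{The set where $f$ is large.} By Plancherel's theorem,
\[
e^{-da}\|f\|_2^2=e^{da}\int|\widehat{\mu_{[0,a)}}(\xi)|^2\,|\widehat{\chi_0}(e^j\xi)|^2\,d\xi .
\]
Let $J=[j-\Delta,a)$, so that $|\widehat{\mu_{[0,a)}}|\le|\widehat{\mu_J}|$. We split the integral according to the level of $\xi$.
\begin{itemize}
\item A frequency with level in $[j-\Delta,j+\Delta]$ marks at least $\beta\Delta$ places in $J$, since $b$ is regular. By Lemma \ref{L6} these frequencies contribute $O(e^{-\gamma\Delta})$.
\item At higher levels $|\widehat{\chi_0}(e^j\xi)|\ll e^{-\Delta}$, because $\int\chi_0=0$. Lemma \ref{L6} with $k=0$ bounds their contribution by $O(e^{-\Delta})$.
\item Lower levels contribute $O(e^{-\Delta})$, by the rapid decay of $\widehat{\chi_0}$.
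\end{itemize}
Hence $\|f\|_2^2\ll e^{da-\gamma\Delta}$.

Let $B=\{|f|\ge e^{-\gamma\Delta/4}\}$. By (\ref{E4}), $|f|\ge\frac12e^{-\gamma\Delta/4}$ on every $\rho$-cube that meets $B$. Since $e^a/\rho=e^{3\Delta}$, it follows that
\begin{equation}\label{E5}
B\text{ meets }O(e^{3d\Delta-\gamma\Delta/2})\text{ of the $\rho$-cubes.}
\end{equation}

\emph{The entropy of a uniform word.} Suppose $e^{-a}<|\xi|\le1/\rho$. The level $j'$ of $\xi$ lies in $[j-\Delta,a)$, so $\xi$ marks at least $\beta\ell$ places in $[j',j'+\ell)$. At most $5r\Delta\le\beta\ell/2$ of them lie below $a$, and the others lie in $W$. These frequencies are covered by $O(e^{3d\Delta})$ balls of radius $e^{-a}$. Apply Lemma \ref{L6} to each of these, and with $k=0$ to the ball $|\xi|\le e^{-a}$. This gives
\[
e^{db}\int_{|\xi|\le1/\rho}|\widehat{\mu_W}|^2\ll e^{\epsilon L}\big(1+e^{3d\Delta-c_1\beta\ell/2}\big)\ll e^{\epsilon L}.
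\]
Let $\Phi\ge0$ be a Schwartz function with $\Phi\ge1$ on $B(0,d)$ and with $\widehat\Phi$ supported in the unit ball. Two independent samples $X,X'$ of $\mu_W$ lie in the same $\rho$-cube with probability at most
\[
\EE\,\Phi\big((X-X')/\rho\big)\ll\rho^d\int_{|\xi|\le1/\rho}|\widehat{\mu_W}|^2 .
\]
Shannon entropy is at least collision entropy, so
\begin{equation}\label{E6}
H_\rho(S(u'_W))\ge d(L+3\Delta)-\epsilon L-O(1).
\end{equation}

\emph{An arbitrary fibre.} Fix $y$, and let $\mathcal U$ be the set of words $u$ on $W$ with $y-S(u)\in B$. Let $\eta$ be given by Proposition \ref{P3} for our $\epsilon$. Suppose that $|\mathcal U|\ge e^{(\sigma-\eta)L}$. Applying the proposition to a uniform element of $\mathcal U$, and using (\ref{E5}) and (\ref{E6}), we get
\[
3d\Delta-\gamma\Delta/2\ge3d\Delta-2\epsilon L-O(1).
\]
This is false for large $\ell$, because $2\epsilon L\le0.08\,\gamma\theta\ell$.

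So $|\mathcal U|<e^{(\sigma-\eta)L}$. By (\ref{E4}) with $\epsilon'=\eta/2$, the words in $\mathcal U$ contribute $O(e^{-\eta L/2})$ to (\ref{E3}). By Lemma \ref{L4} the other words contribute $O(e^{\epsilon L-\gamma\Delta/4})$. Both bounds are exponentially small in $\ell$.
\end{proof}

Call $y\in\R^d$ \emph{$b$-good} if $F_{b,b-2\ell}(y)\ge\kappa$. For large $n$ the function $F_{b,b-2\ell}$ is supported in $B(0,2C_0e^b)$, so all $b$-good points lie in this ball. Call a word \emph{varied} if, in each base, its digits are not all equal.

\begin{lem}\label{L8}
The following hold for large $n$.

(a) For every $b\ge2\ell$, some ball of radius $e^{b-3r\ell}$ consists of $b$-good points.

(b) If $b$ is regular and $y$ is $b$-good, then there is a varied word $u$ on $[b-2\ell,b)$ such that $y-S(u)$ is $(b-2\ell)$-good.
\end{lem}

\begin{proof}
(a) The function $F_{b,b-2\ell}$ has integral $e^{db}$, and $B(0,3C_0)$ has volume at most $1/(2\kappa)$. So the maximum of $F_{b,b-2\ell}$ is at least $2\kappa$. Its gradient is $O(e^{2r\ell-b})$, and (a) follows.

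(b) Put $b'=b-2\ell$, $J=[b',b)$ and $A=F_{b,b'}(y)\ge\kappa$. By Lemma \ref{L7},
\begin{equation}\label{E7}
A-o(1)\le F_{b,b-4\ell}(y)=e^{2d\ell}\,\EE F_{b',b'-2\ell}(y-S(u'_J)).
\end{equation}
Only words with $|y-S(u)|\le2C_0e^{b'}$ contribute. By the lower bound on $\psi$,
\[
e^{2d\ell}\,\PP\big(|y-S(u'_J)|\le2C_0e^{b'}\big)\le A/(2\kappa).
\]
The digits of such a word in any one base determine the word up to $O(1)$ possibilities. So only $O(1)$ of these words are not varied. Lemma \ref{L4} gives $\|F_{b',b'-2\ell}\|_\infty\ll e^{\s\igma\ell}$, so their contribution to (\ref{E7}) is $O(e^{-\sigma\ell})$. If (b) failed, (\ref{E7}) would give $A-o(1)\le A/2+o(1)$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $b_0$ be the largest multiple of $2\ell$ not exceeding $n$. For $b=b_0,b_0-2\ell,\dots$ we construct $y_b\in\Z^d$ with $|y_b|\le2C_0e^b$, starting from $y_{b_0}=0$. We index the coordinates of $\R^d$ by $i=2,\dots,r$.

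Suppose that $b'=b-2\ell\ge4r\ell$. If $b$ is regular and $y_b$ is $b$-good, take $u$ from Lemma \ref{L8}(b) and put $y_{b'}=y_b-S(u)$.

Otherwise take any varied word $u$ on $[b',b)$. By Lemma \ref{L8}(a) there is a \emph{correction} $h\in\Z^d$ such that $y_{b'}=y_b-S(u)-h$ is $b'$-good, and each $h_i$ is a multiple of the largest power of $g_i$ not exceeding $e^{b'-4r\ell}$. Note that $|h|\ll e^b$. In both cases $y_{b'}$ is $b'$-good.

Once $b-2\ell<4r\ell$, take any word $u$ on $[0,b)$ and make the final correction $h=y_b-S(u)$.

Together the chosen words form a word $u$ on $[0,b_0)$. Put $x_i=\sum_ku_{i,k}g_i^k$, and let $h^*$ be the sum of the corrections. By construction $S(u)+h^*=0$. Hence $x:=x_1$ satisfies
\begin{equation}\label{E8}
x=x_i+h^*_i\qquad(2\le i\le r).
\end{equation}
Clearly $\mathcal E_1(x)=0$. The top word is varied, so $e^{n-4\ell}\le x\ll e^{b_0}$.

Apart from the first and last steps, a correction is made only when $b$ is not regular. By Lemma \ref{L5} the number of corrections is therefore $O(n^{1-c_0\theta})$. For each correction, the non-zero base $g_i$ digits of $|h_i|$ lie in a zone of $O(\ell)$ consecutive positions, and each position belongs to $O(1)$ zones. So the carries in the addition (\ref{E8}) are bounded.

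Outside the zones, a carry falls into $\{-1,0,1\}$ within $O(1)$ positions. After that, a non-zero carry survives only along a run of digits of $x_i$ that are all equal to $0$ or all equal to $g_i-1$. Since our words are varied, it disappears within $O(\ell)$ positions, or reaches another zone or the top. Thus the expansions of $x$ and $x_i$ differ in $O(\ell n^{1-c_0\theta})$ positions. As $\log x\sim n$, the theorem holds for any $c<c_0\theta$.
\end{proof}

\section{Auxiliary results on slices}\label{S4}

We use the following result, which is the corollary on intersections of the higher rank slicing theorem in \cite[Section 1]{CS}.

\begin{thm*}[Corso and Shmerkin]
Let $p_1,\dots,p_r\ge2$ be pairwise multiplicatively independent integers. Let $A_i\subset\R/\Z$ be closed and invariant under multiplication by $p_i$, and regard $A_i$ as a subset of $[0,1)$. Then for all invertible affine maps $f_i:\R\to\R$,
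\[
\overline{\dim}_B\bigcap_{i=1}^rf_i(A_i)\le\max\Big\{\sum_{i=1}^r\dim_HA_i-(r-1),\,0\Big\}.
\]
\end{thm*}

\begin{proof}[Proof of Lemma \ref{L4}]
We pass from intersections to approximate intersections by compactness. Let $M$ be a common period of $Q$, and extend $Q$ periodically to negative $k$. For $t\in\Z$ let $K_{i,t}$ be the set of sums $\sum_{k\ge1}x_kg_i^{-k}$, where $x_k\in D_i$ if $(i,t-k)\in Q$ and $x_k=0$ otherwise. There are finitely many such sets, and $K_{i,t}$ is invariant modulo $1$ under multiplication by $g_i^M$.

Consider tuples $\mathbf K=(K_1,\dots,K_r)$, where $K_i$ is the image of some $K_{i,t}$ under an affine map with slope in $[1,g]$. By the theorem, $\bigcap_iK_i$ has upper box dimension at most $s_Q-d$. Put $\alpha=s_Q-d+\epsilon$. For a fixed large constant $C$, let
\[
T_m(\mathbf K)=\{x\in[0,1]:\operatorname{dist}(x,K_i)\le Ce^{-m}\text{ for all }i\}.
\]
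Let $N(m)$ be the supremum over $\mathbf K$ of the number of intervals of length $e^{-m}$ needed to cover $T_m(\mathbf K)$.

Near an interval of length $e^{-m_0}$, each $K_i$ is a union of $O(1)$ sets of the same type scaled by $e^{-m_0}$. So for $m\ge m_0$, the part of $T_m(\mathbf K)$ in that interval is covered by $C'N(m-m_0)$ intervals of length $e^{-m}$, where $C'$ is a constant.

For each $\mathbf K$ there is $m_0\ge1$ such that a neighbourhood of $\bigcap_iK_i$ is covered by at most $e^{\alpha m_0}/C'$ intervals of length $e^{-m_0}$. This neighbourhood contains $T_m(\mathbf K')$ when $\mathbf K'$ is close to $\mathbf K$ and $m$ is large. Only a compact family of tuples can have $T_m\neq\emptyset$. Hence, for all large $m$,
\[
N(m)\le\max_{m_0}e^{\alpha m_0}N(m-m_0),
\]
where $m_0$ runs over a fixed finite set. By induction $N(m)\ll e^{\alpha m}$.

Now let $u$ be a word on $J\cap Q$ with $|S(u)-y|\le e^a$. Put $x_1=\sum_ku_{1,k}g_1^k$, $y_1=0$ and $b_i=\lceil b/\log g_i\rceil$. Then $e^{-b}x_1$ lies in $[0,g]$, and is within $Ce^{-|J|}$ of each of the sets $e^{-b}(g_i^{b_i}K_{i,b_i}-y_i)$. Moreover, knowing $x_1$ to within $e^a$ determines $u$ up to $O(1)$ possibilities. So there are $O(e^{\alpha|J|})$ such words, out of $e^{s_Q|J|+O(1)}$.
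\end{proof}

For the rest of this section and in the next, $W=[a,a+L)$ and $u$ satisfies (\ref{E2}). For an interval $J\subset W$, let $J^+$ and $J^-$ be the parts of $W$ above and below $J$. The \emph{$R$-blocks} are the intervals obtained by cutting $W$ into pieces of length $R$, starting from the top. The lowest one may be shorter.

The next lemma says that a short block of $u$ is nearly uniform, even given the digits far above it.

\begin{lem}\label{L9}
Given an integer $R\ge1$ and $\epsilon'>0$, there are $\eta>0$ and a multiple $R'>R$ of $R$ such that, if (\ref{E2}) holds and $L\ge R'$, then
\[
\sum_J\Big(H(u'_J)-H(u_J\mid u_{(J')^+})\Big)\le\epsilon'L .
\]
Here $J$ runs over the $R$-blocks, and $J'$ is the $R'$-block containing $J$.
\end{lem}

\begin{proof}
Choose $M>2R+1$ with $s\,(1-(2R+1)/M)>d$. Consider the $M^r$ sets of places $E$ which consist, in each base, of $2R+1$ consecutive residue classes modulo $M$. The places of any $R$-block are contained in at least one of these sets.

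Fix $E$ and an $R'$-block $J'$. Given $u_{(J')^+}$ and $u_{J'\cap E}$, the vector $S(u_{J'\setminus E})$ is confined to a ball of radius $O(Ce^{\min J'})$. By Lemma \ref{L4},
\[
H(u_{J'\setminus E}\mid u_{(J')^+},u_{J'\cap E})\le H(u'_{J'\setminus E})-d|J'|+o(R'),
\]
where $o(R')$ refers to $R'\to\infty$ with $R$ and $C$ fixed. Therefore
\[
H(u'_{J'\cap E})-H(u_{J'\cap E}\mid u_{(J')^+})\le H(u'_{J'})-d|J'|-H(u_{J'}\mid u_{(J')^+})+o(R').
\]
By the chain rule and (\ref{E2}), the right-hand sides sum over $J'$ to at most $(\eta+o(1))L$. By subadditivity of entropy, the left-hand side is at least the sum of the terms in the lemma over those $J\subset J'$ whose places lie in $E$. All these terms are non-negative. Summing over $E$, we bound the sum in the lemma by $M^r(\eta+o(1))L$.
\end{proof}

\section{Proof of Proposition \ref{P3}}\label{S5}

We may assume $\epsilon<1$. It is enough to prove the inequality with $12\epsilon$ in place of $\epsilon$. Throughout, $u'=u'_W$.

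\emph{Step 1: an auxiliary array.} Let $N(K)$ be the largest number of arrays with entries in $\{0,\dots,K\}$, indexed by the places in $W$, that $S$ maps into a single $\rho$-cube. We have $0\le\log N(K)\ll L\log(K+1)$. So there is $K\le K_0(\epsilon)$ with
\[
N(K+g)\le e^{\epsilon L}N(K).
\]
Let $\tau$ be uniformly distributed on the $N(K)$ arrays belonging to a cube that attains the maximum. Take $\tau$, $u$ and $u'$ independent, and put
\[
z=\tau+u,\qquad v=\tau+u' .
\]
The entries of $z$ are at most $K+g$, and $S(\tau)$ lies in a fixed $\rho$-cube. Hence
\[
H(z)\le H_\rho(S(z))+\log N(K+g)\le H_\rho(S(u))+H(\tau)+\epsilon L+O(1).
\]
Also, $v$ determines the cube containing $S(u')$ up to $O(1)$ possibilities. Hence
\[
H(v)=H(\tau)+I(v;u')\ge H(\tau)+H_\rho(S(u'))-O(1).
\]
It therefore suffices to show that
\begin{equation}\label{E9}
H(v)-H(z)\le(d+10\epsilon)L .
\end{equation}

Choose $\Lambda=\Lambda(\epsilon)$ such that each of $\tau,z,v$ takes at most $e^{\Lambda|J|}$ values on any interval $J$ of length at least $1$. Put $m=\lceil2\Lambda/\epsilon\rceil$. Choose an integer $R_0$ large in terms of $\epsilon$, $K_0$ and $C$. Then choose $R_1,\dots,R_{m^2}$ successively, taking $R_{k+1}$ from Lemma \ref{L9} with
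\[
R=R_k,\qquad\epsilon'=\epsilon^2/(8\Lambda^2R_k).
\]
Finally, take $\eta\le\epsilon$ small enough for all these applications of the lemma, and take $L_0$ large. Let $\J_k$ be the set of $R_k$-blocks. Then $|\J_k|\le2L/R_k$.

\emph{Step 2: the first choice of scales.} Put
\[
P_k=\sum_{J\in\J_k}H(z_J\mid z_{J^+},v_{J^-}),\qquad V_k=\sum_{J\in\J_k}H(v_J\mid z_{J^+},v_{J^-}).
\]
The $J$-term of $V_k-P_k$ equals $H(z_{J^+},v_J,v_{J^-})-H(z_{J^+},z_J,v_{J^-})$. These terms telescope, so
\[
V_k-P_k=H(v)-H(z)\quad\text{for every }k .
\]
By the chain rule, and since conditioning reduces entropy,
\[
0\le P_0\le P_1\le\dots\le P_{m^2}\le H(z)\le\Lambda L .
\]
So there are $k_0$ and $k_1=k_0+m$ with $P_{k_1}-P_{k_0}\le\epsilon L$.

For $k\le k_1$ and $J\in\J_k$, let $\hat J\in\J_{k_1}$ be the block containing $J$, and put
\[
X_J=(z_{J^+},\,v_{\hat J^-}).
\]
The chain rule gives $P_{k_1}=\sum_{J\in\J_k}H(z_J\mid X_J)$. Dropping part of the conditioning gives $V_k\le\sum_{J\in\J_k}H(v_J\mid X_J)$. Hence, for $k_0\le k\le k_1$,
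\begin{equation}\label{E10}
H(v)-H(z)\le\epsilon L+\sum_{J\in\J_k}\big(H(v_J\mid X_J)-H(z_J\mid X_J)\big).
\end{equation}

\emph{Step 3: the second choice of scales.} The numbers $T_k=\sum_{J\in\J_k}H(\tau_J\mid X_J)$ lie in $[0,2\Lambda L]$. So we can fix $k\in[k_0,k_1)$ with $T_k-T_{k+1}\le\epsilon L$.

From now on $J\in\J_k$, and $J'\in\J_{k+1}$ is the block containing it. Write $J^*=J'\cap J^+$, and put
\[
Y_J=(X_{J'},\,\tau_{J^*}),\qquad Z_J=(Y_J,\,u_{J^*}),\qquad\lambda_J=I(\tau_J;u_{J^*}\mid Y_J).
\]
Note that $Z_J$ determines both $X_J$ and $Y_J$. By the chain rule, $T_{k+1}=\sum_JH(\tau_J\mid Y_J)$.

Since $u'_J$ is independent of $(\tau_J,Z_J)$,
\begin{align*}
H(v_J\mid X_J)&\le H(v_J\mid Z_J)+I(\tau_J;Z_J\mid X_J)\\
&\le H(v_J\mid Y_J)+H(\tau_J\mid X_J)-H(\tau_J\mid Y_J)+\lambda_J .
\end{align*}
In the other direction,
\begin{align*}
H(z_J\mid X_J)\ge H(z_J\mid Z_J)&\ge H(z_J\mid Y_J)-I(\tau_J,u_J;u_{J^*}\mid Y_J)\\
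&\ge H(z_J\mid Y_J)-\lambda_J-\big(H(u'_J)-H(u_J\mid u_{J^+})\big).
\end{align*}
For the last inequality, observe that $(Z_J,\tau_J)$ is a function of $(\tau,u',u_{J^+})$. This gives $H(u_J\mid Z_J,\tau_J)\ge H(u_J\mid u_{J^+})$.

The last brackets sum over $J$ to $H(u')-H(u)$, which is at most $(d+2\epsilon)L$ by (\ref{E2}). Substituting into (\ref{E10}), we obtain
\begin{equation}\label{E11}
H(v)-H(z)\le(d+4\epsilon)L+2\sum_J\lambda_J+\sum_J\big(H(v_J\mid Y_J)-H(z_J\mid Y_J)\big).
\end{equation}

\emph{Step 4: the terms $\lambda_J$.} Expand $H(\tau_{J'},u_{J'}\mid X_{J'})$ by the chain rule in two ways. In the first, reveal $\tau_J$ and $u_J$ alternately, starting from the top. In the second, reveal all of $\tau_{J'}$ before $u_{J'}$. Comparing the two expansions gives
\[
\sum_{J\subset J'}\lambda_J=\sum_{J\subset J'}H(u_J\mid Z_J,\tau_J)-H(u_{J'}\mid X_{J'},\tau_{J'}).
\]
The subtracted term is at least $H(u_{J'}\mid u_{(J')^+})$, and these lower bounds sum over $J'$ to $H(u)$.

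For the other terms, write
\[
S(u_J)=S(z)-S(z_{J^+})-S(\tau_J)-S(z_{J^-}).
\]
Here $S(z)$ lies in a fixed ball of radius $O(Ce^a)$, and $S(z_{J^-})=O((K_0+g)e^{\min J})$. So $(Z_J,\tau_J)$ confines $S(u_J)$ to a ball of radius $O_{C,K_0}(e^{\min J})$. By Lemma \ref{L4} and the choice of $R_0$,
\[
H(u_J\mid Z_J,\tau_J)\le\sigma|J|+\epsilon R_k/2 .
\]
Hence
\begin{equation}\label{E12}
\sum_J\lambda_J\le(\sigma+\epsilon)L-H(u)\le2\epsilon L .
\end{equation}

\emph{Step 5: the last sum.} Put $\omega_J=H(u'_J)-H(u_J\mid u_{(J')^+})$. The pair $(Y_J,\tau_J)$ is a function of $(\tau,u'_{\hat J^-},u_{(J')^+})$. Given this triple, the law of $u_J$ depends only on $u_{(J')^+}$. By Pinsker's inequality we can couple $u_J$ with a uniform word $u''_J$, independent of the triple, so that
\[
\PP(u_J\ne u''_J)\le\sqrt{\omega_J}.
\]
The pair $(Y_J,\tau_J+u''_J)$ has the same law as $(Y_J,v_J)$. Fano's inequality therefore gives
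\[
H(v_J\mid Y_J)-H(z_J\mid Y_J)\le1+\Lambda R_k\sqrt{\omega_J}.
\]
Lemma \ref{L9} says that $\sum_J\omega_J\le\epsilon'L$. By Cauchy--Schwarz, the last sum in (\ref{E11}) is at most
\[
2L/R_0+\Lambda\sqrt{2\epsilon'R_k}\,L\le\epsilon L .
\]
Together with (\ref{E11}) and (\ref{E12}), this proves (\ref{E9}). \qed

\section{Proofs of auxiliary lemmas}\label{S6}

\begin{proof}[Proof of Lemma \ref{L6}]
The transform $\widehat{\mu_J}(\xi)$ is a product of one factor for each place in $J$. At a marked place the squared modulus of this factor is at most $e^{-c'}$, for a constant $c'\in(0,1)$.

Choose $M$ with $s(1-1/M)>d$. For $t$ modulo $M$, let $Q_t$ be the set of places whose second coordinate is not congruent to $t$. Let $\nu_t$ be the law of $S(u'_{J\cap Q_t})$. Each $\xi\in\Xi$ marks at least $k/M$ places of $J$ outside some $Q_t$. So on $\Xi$,
\[
|\widehat{\mu_J}|^2\le e^{-c'k/M}\sum_t|\widehat{\nu_t}|^2 .
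\]
Let $\xi_0$ be the centre of the ball containing $\Xi$, and let $\Phi$ be as in the proof of Lemma \ref{L7}. If $X,X'$ are independent with law $\nu_t$, then
\[
\int|\widehat{\nu_t}(\xi)|^2\,\Phi(e^a(\xi-\xi_0))\,d\xi\ll e^{-da}\,\PP(|X-X'|\le e^a).
\]
By Lemma \ref{L4} this is $O_\epsilon(e^{-db+\epsilon|J|})$. Take $c_1=c'/M$.
\end{proof}

For Lemma \ref{L5} we need the standard lower bound for linear forms in logarithms \cite[Theorem 3.1]{B}. It gives $A>0$ such that, for $i\ne t$ and positive integers $h,h'$,
\begin{equation}\label{E13}
|g_t^{h}g_i^{-h'}-1|\gg(h+h')^{-A}.
\end{equation}
Let $\mathcal Z_n$ be the set of $b\in\Z^r$ with $0\le b_1\le3n$ and $|b_i\log g_i-b_1\log g_1|\le\log g$ for all $i$. For $b\in\mathcal Z_n$, the coordinate $b_1$ determines $b$ up to $O(1)$ possibilities.

\begin{lem}\label{L10}
There is $c_2>0$ such that, for all $U\in\R^r\setminus\{0\}$ and $\delta>0$, the number of $b\in\mathcal Z_n$ with
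\begin{equation}\label{E14}
\Big|\sum_{i=1}^rU_ig_i^{-b_i}\Big|\le\delta|U|g_1^{-b_1}
\end{equation}
is $O(n(\delta+1/n)^{c_2})$.
\end{lem}

\begin{proof}
We use induction on the number of non-zero coordinates of $U$. If there is only one, then (\ref{E14}) has no solution unless $\delta\gg1$.

Suppose there are at least two, and that (\ref{E14}) has $\alpha n$ solutions. We may assume that $\alpha n$ exceeds a large constant. Select $\gg\alpha n$ solutions whose first coordinates are separated by a large constant, and order them by first coordinate. At least half of the consecutive differences $h$ satisfy $h_1\ll1/\alpha$, and there are $O(1/\alpha)$ possible such differences. So there is a vector $h$, with $1\le h_i\ll1/\alpha$ for all $i$, such that $b$ and $b+h$ are both solutions for $\gg\alpha^2n$ values of $b$.

Let $U_t$ be a non-zero coordinate of least modulus. Multiply the sum for $b+h$ by $g_t^{h_t}$, which is comparable to $g_1^{h_1}$, and subtract the sum for $b$. This gives
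\[
\Big|\sum_iU'_ig_i^{-b_i}\Big|\ll\delta|U|g_1^{-b_1},\qquad U'_i=U_i\,(g_t^{h_t}g_i^{-h_i}-1).
\]
Here $U'_t=0$, and $|U'|\gg\alpha^A|U|$ by (\ref{E13}). If $c'$ is the exponent from the induction hypothesis, then $\alpha^2\ll(\delta\alpha^{-A}+1/n)^{c'}$. Since $\alpha\ll1$, we get $\alpha^{2+Ac'}\ll(\delta+1/n)^{c'}$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L5}]
We may assume that $m$ is large. Suppose that $\xi$ has level $j\le n$ and marks fewer than $\beta m$ places in $[j,j+m)$. For each place $(i,k)$ in this interval, let $K_{i,k}$ be an integer nearest to $q_i\xi_ig_i^k$. The first of these integers in each base is $O(1)$. We always have $K_{i,k+1}=g_iK_{i,k}+O(1)$, and the error vanishes if $(i,k)$ is not marked.

Let $(i,b_i)$ be the last place of base $g_i$ in $[j,j+m)$, and put $U_i=K_{i,b_i}/q_i$. Count the possible positions of the marks and the possible errors there. This shows that $U$ belongs to a set that is independent of $j$ and has $O(e^{\phi(\beta)m})$ elements, where $\phi(\beta)\to0$ as $\beta\to0$. Fix $\beta$ with $\phi(\beta)\le c_2/2$.

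We have $b\in\mathcal Z_n$ and $|U|\asymp e^m$. Also $\xi_i=U_ig_i^{-b_i}+O(g_1^{-b_1})$. Since $\sum_i\xi_i=0$, the vector $b$ satisfies (\ref{E14}) with $\delta\asymp e^{-m}$, and $e^{-m}\ge1/n$. By Lemma \ref{L10}, each $U$ allows $O(ne^{-c_2m})$ vectors $b$. Each $b$ determines $j$ up to $O(1)$ possibilities. The lemma follows with $c_0=\min\{c_2,1\}/2$.
\end{proof}

\end{document}
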